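\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\loc}{\mathrm{loc}}
\begin{document}
\title{Generic singularities and grow-up rates of\\ inhomogeneous semilinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\pl_tu-\Delta u=\lambda e^{p(x)+u}$ in a bounded smooth domain $\Omega\subset\R^N$, with no symmetry assumption. For $N\ge10$ the extremal stationary solution may be singular, and solutions of the heat equation then grow up. For radial data there is one singular point, with an explicit profile. For general data the singular set is known to have dimension at most $N-10$, but the possible profiles have not been classified.

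We prove that the radial picture is the generic one in every domain. If $N\ge11$, then for $p$ in an open dense subset of $C(\overline\Omega)$ the extremal solution is either bounded or has exactly one singular point, where it has the Joseph--Lundgren profile. Both alternatives occur on open sets. If $N=10$, the extremal solution is generically bounded. For $N\ge11$ we deduce that generic grow-up obeys the same linear law as in the ball, and we show that no $p$ produces faster grow-up in the interior than this law allows.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^N$, $N\ge10$, be a bounded connected smooth domain. This paper is concerned with the heat equation
\begin{equation}\label{P}
\begin{cases}
\pl_tu-\Delta u=\lambda e^{p(x)+u}&\text{in }\Omega\times(0,\infty),\qquad u=0\ \text{ on }\pl\Omega\times(0,\infty),\\
u(\cdot,0)=u_0&\text{in }\Omega,
\end{cases}
\end{equation}
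and with its steady states
\begin{equation}\label{E}
-\Delta v=\lambda e^{p(x)+v}\quad\text{in }\Omega,\qquad v=0\quad\text{on }\pl\Omega,
\end{equation}
where $\lambda>0$ and $p\in C(\overline\Omega)$. If $p$ is smooth and vanishes on $\pl\Omega$, then $u+p$ solves $\pl_tu-\Delta u=\lambda e^u-f$ with $f=\Delta p$. Thus \eqref{P} contains the inhomogeneous equation of Kumagai and Oka \cite{KO}. Throughout, we write
\[
n:=N-2,\qquad \gamma:=\tfrac12\big(n-\sqrt{n(n-8)}\big),\qquad C_0(x):=-2\log|x|+\log 2n,
\]
so that $\gamma(n-\gamma)=2n$. For a potential $V\ge0$ we set
\[
Q_V(\xi):=\int|\nabla\xi|^2-V\xi^2\,dx,\qquad \mu_1(V):=\inf\{Q_V(\xi);\ \xi\in C_c^\infty(\Omega),\ \|\xi\|_{L^2}=1\}.
\]
We call $V$ \emph{stable} in an open set $D$ if $Q_V\ge0$ on $C^\infty_c(D)$. A solution $v$ of \eqref{E} is stable if $\lambda e^{p+v}$ is stable.

Our goal is to determine the singularities of the extremal solution of \eqref{E} for typical $p$, and from them the large-time behavior of \eqref{P}.

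\subsection{Classical results}
The following facts are standard. They are usually stated for $p=0$, and a positive continuous weight does not affect their proofs.

\begin{prop}[see \cite{CR,BCMR,BV,Dup}]\label{known}
There is $\lambda^*=\lambda^*(p)\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] For $\lambda<\lambda^*$, \eqref{E} has a bounded solution $v_\lambda$ such that $V_\lambda:=\lambda e^{p+v_\lambda}$ satisfies $\mu_1(V_\lambda)>0$. It increases with $\lambda$ and depends smoothly on $(\lambda,p)$. For $\lambda>\lambda^*$ there is no solution.
\item[(ii)] The \emph{extremal solution} $v^*:=\lim_{\lambda\uparrow\lambda^*}v_\lambda\in H^1_0(\Omega)$ is a stable solution for $\lambda=\lambda^*$. The $L^2$ norm of $V^*:=\lambda^*e^{p+v^*}$ is bounded in terms of $\Omega$ and $\|p\|_{L^\infty}$.
\item[(iii)] For each $\lambda$ there is at most one stable solution $v\in H^1_0(\Omega)$. It has $\lambda=\lambda^*$ if and only if $v$ is unbounded or $\mu_1(\lambda e^{p+v})=0$.
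\item[(iv)] The function $\log\lambda^*$ is concave and $1$-Lipschitz on $C(\overline\Omega)$.
\end{enumerate}
\end{prop}

In dimensions $N\le9$ the extremal solution is bounded \cite{CR}, and this remains true for all convex superlinear nonlinearities \cite{CFRS}. For $N\ge10$, $\Omega=B_1$ and $p=0$, one has $V^*=e^{C_0}$ \cite{JL,BV}, and the solutions of \eqref{P} below $v^*$ grow up when $\lambda=\lambda^*$ \cite{PV}. For $N\ge11$, Dold, Galaktionov, Lacey and V\'azquez \cite{DGLV} found the rate
\begin{equation}\label{ball}
\|u(t)\|_{L^\infty}=\frac{2\mu_1(V^*)}{\gamma}\,t+O(1).
\end{equation}
Kumagai and Oka \cite{KO} extended \eqref{ball} to radial $f\ge0$ below a threshold. They also determined the slower rates at the threshold and showed that $v^*$ is bounded above it. The case $N=10$ was treated formally in \cite{GK} and rigorously in \cite{Ku}.

Much less is known without symmetry. D\'avila and Dupaigne \cite{DD} proved that for $N\ge11$ the singularity $C_0$ survives small deformations of the ball, while $v^*$ is bounded on certain thin domains. Wang \cite{Wa} proved that the singular set of a stable solution has dimension at most $N-10$. The stable solution $-2\log|x'|+\log16$, $x'\in\R^{10}$, shows that this bound is optimal. Brezis \cite[Open problem 4]{Br} asked whether the linearized potential behaves like $|x-x_0|^{-2}$ at an isolated singularity. For general nonlinearities the pointwise statement is false \cite{Vi}, and Figalli and Franceschini \cite{FF} proved an averaged version. These results leave open which singularities one should expect away from the ball, and hence whether \eqref{ball} is typical.

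\subsection{Inhomogeneous stationary problem}
We single out two classes of data. Let $\cR$ be the set of $p\in C(\overline\Omega)$ for which $v^*$ is bounded. Let $\cS$ be the set of $p$ for which $\mu_1(V^*)>0$ and there is $x_0\in\Omega$ such that $v^*$ is bounded outside every neighborhood of $x_0$ and
\[
\lim_{x\to x_0}|x-x_0|^2\,V^*(x)=2(N-2).
\]
Our main result is the following.

\begin{thm}\label{main}
Let $\Omega\subset\R^N$ be any bounded connected smooth domain.
\begin{enumerate}
\item[(i)] If $N\ge11$, then $\cR$ and $\cS$ are nonempty and open, and $\cR\cup\cS$ is dense in $C(\overline\Omega)$.
\item[(ii)] If $N=10$, then $\cR$ is open and dense in $C(\overline\Omega)$.
\end{enumerate}
In both cases a given $p$ can be approximated without changing its values on $\pl\Omega$.
\end{thm}

\begin{remark}\,
\begin{enumerate}
\item[(i)] In every dimension, therefore, multiple singular points, singular sets of positive dimension and non-radial profiles can all be removed by a small perturbation. For $N\ge11$ the singularity $C_0$ cannot.
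\item[(ii)] Since the sets are open, the approximating data can be taken smooth. For the equation of \cite{KO}, every Lipschitz $f$, radial or not, is a limit of smooth forcing terms for which the dichotomy holds, in the norm $\|\Delta^{-1}f\|_{L^\infty}$.
\item[(iii)] The uniform norm is invariant under the scaling of the equation, and the proof depends on this. We do not prove density in $C^k(\overline\Omega)$. For $N=10$ the topology matters, since the singular solutions of \cite{KO} below the threshold persist under small radial changes of $f$.
\end{enumerate}
\end{remark}

\subsection{Inhomogeneous parabolic problem}
Let $\lambda=\lambda^*$ and assume that
\begin{equation}\label{u0}
u_0\in C(\overline\Omega),\qquad 0\le u_0\le v_{\lambda_0}\quad\text{for some }\lambda_0<\lambda^*.
\end{equation}
The solution of \eqref{P} is then global and stays below $v^*$ \cite{BCMR}. It is bounded if $p\in\cR$. The next theorem covers the other generic alternative, and gives a bound that needs no information on the singular set.

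\begin{thm}\label{rate}
Assume that $N\ge11$, $\lambda=\lambda^*$ and \eqref{u0}.
\begin{enumerate}
\item[(i)] For every $p\in C(\overline\Omega)$ and every $\Omega'\Subset\Omega$,
\[
\limsup_{t\to\infty}\frac1t\,\|u(t)\|_{L^\infty(\Omega')}\le\frac{2\mu_1(V^*)}{\gamma}.
\]
\item[(ii)] If $p\in\cS$, then $\displaystyle\lim_{t\to\infty}\frac1t\,\|u(t)\|_{L^\infty(\Omega)}=\frac{2\mu_1(V^*)}{\gamma}>0$.
\end{enumerate}
\end{thm}

Thus the leading term in \eqref{ball} is both the generic rate and the fastest interior rate. Unlike \cite{DGLV,KO}, we do not estimate the remainder by $O(1)$.

\subsection{Mechanism of the selection of singularities}
Near a singular point, $v^*$ is modeled on a stable solution $C=-2\log|x|+\log q(x/|x|)$, which we call a cone. A perturbation of the data excites Jacobi fields $|x|^{-\beta}\phi(x/|x|)$, and those with $\beta>0$ grow toward the singular point. The principal one is absorbed by changing $\lambda^*$, and the fields $\pl_iC$, which have $\beta=1$, are absorbed by moving the point. For $C=C_0$ there are no others. Since the mean of $q$ is always $2n$, the eigenvalue inequality of Hersch \cite{He} and El Soufi and Ilias \cite{EI} gives a further field with $\beta>1$ whenever $q$ is smooth and nonconstant. On a cylindrical cone, modulation along the axis gives such a field. Exciting it lowers the density of the singularity.

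The main difficulty is to make this local instability act on the global problem, when the cones are unclassified and may be singular away from the vertex. We argue by contradiction. If no data near $p$ belong to $\cR$, then stability cannot be lost along any path of bounded solutions with nearby data. This allows us to modify solutions at arbitrarily small scales without ever checking their stability. We then take a cone of least density among all those that can be produced in this way, and show that it is $C_0$.

The selection of singularities by the instability of a monotone quantity follows Colding and Minicozzi \cite{CM}. For self-similar blow-up of semilinear heat equations it has been developed in \cite{WWW,GL}. The smooth solutions below a cone used in Section~\ref{sec-dense} play the role of the leaves of Hardt and Simon \cite{HS}, and Lemma~\ref{leaf} contains an analogue of a Liouville theorem of Simon \cite{Si}.

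Section~\ref{sec-ell} collects the properties of cones and proves openness. Section~\ref{sec-inst} proves the instability of the cones other than $C_0$. Section~\ref{sec-dense} proves density, and Section~\ref{sec-rate} proves Theorem~\ref{rate}. The letter $K$ denotes positive constants that may change from line to line.

\section{Singular solutions of the elliptic equation}\label{sec-ell}
A \emph{stable solution} in an open set $D$ is a function $u\in H^1_\loc(D)$ such that $-\Delta u=V:=e^{p+u}\in L^1_\loc(D)$ and $V$ is stable in $D$. We take $p=0$ unless it is mentioned. A point is \emph{regular} if $u$ is bounded near it, and \emph{singular} otherwise. By Lemma~\ref{eps}, $V\in L^2_\loc$ and $u\in W^{2,2}_\loc$.

\subsection{Compactness and cones}
\begin{lem}\label{cpt}
Let $u_j$ be stable solutions in a connected open set, with data $p_j\to p$ locally uniformly. Along a subsequence, either $u_j\to-\infty$ locally uniformly, or $u_j\to u$ in $H^1_\loc$ and $V_j\to V$ in $L^1_\loc$, where $u$ is a stable solution. In the second case the convergence holds in $C^1_\loc$ on the regular set of $u$.
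\end{lem}
\begin{proof}
In a small ball write $u_j=z_j+h_j$, where $z_j\ge0$ is the Newton potential of $V_j$ in that ball and $h_j$ is harmonic. By Lemma~\ref{eps}~(i), $V_j$ is bounded in $L^2$, so $z_j$ is bounded in $W^{2,2}$. The subharmonic functions $e^{h_j}\le e^{u_j}$ are bounded in $L^1$, so $h_j$ is locally bounded above. By Harnack's inequality, a subsequence of $h_j$ either converges or tends to $-\infty$. The $L^2$ bound then gives the convergence of $V_j$ in $L^1$. The uniform statements follow from Lemma~\ref{eps}~(ii).
\end{proof}

Set $U_{x_0,r}(x):=U(x_0+rx)+2\log r$ and
\[
\cE(U):=\int_{B_1}\Big(\frac12|\nabla U|^2-e^U\Big)dx+2\int_{\pl B_1}U\,dS.
\]
Suppose that $U\in W^{2,2}_\loc$, $e^U\in L^2_\loc$ and $-\Delta U=e^U+F$ with $F$ bounded. Let $Z:=(x-x_0)\cdot\nabla U+2$. Since $r\pl_rU_{x_0,r}=Z(x_0+r\,\cdot)$, one integration by parts gives the monotonicity formula (compare \cite{DH})
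\begin{equation}\label{mono}
\frac{d}{dr}\cE(U_{x_0,r})=r^{-N}\int_{\pl B_r(x_0)}Z^2\,dS+r^{1-N}\int_{B_r(x_0)}FZ\,dx.
\end{equation}

A \emph{cone} is a stable solution $C$ in $\R^N$ with $C_{0,r}=C$ for all $r>0$. Its \emph{density} is $\Theta(C):=\cE(C)$. Integrating the equation gives
\begin{equation}\label{mass}
\int_{B_1}e^C\,dx=2|\pl B_1|.
\end{equation}
By Lemma~\ref{cpt}, the cones form a compact set on which $\Theta$ is continuous.

Let $x_0$ be a singular point of a stable solution $U$. Lemma~\ref{eps}~(ii) excludes the first alternative of Lemma~\ref{cpt} for $U_{x_0,r}$ as $r\to0$. By \eqref{mono}, every subsequential limit is a cone, called a \emph{tangent cone}, and its density is $\Theta(U,x_0):=\lim_{r\to0}\cE(U_{x_0,r})$. In the same way, if $U$ is entire, then $\{U_{0,r}\}_{r\ge1}$ is precompact and its limits as $r\to\infty$ are cones.

\begin{lem}\label{strong}
Let $U\le\widetilde U$ be stable solutions in a connected open set. If $U$ has a singular point, then $U=\widetilde U$.
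\end{lem}
\begin{proof}
Otherwise the superharmonic function $\widetilde U-U$ is at least some $c>0$ near that point. Tangent cones taken along a common sequence then satisfy $C+c\le\widetilde C$, which contradicts \eqref{mass}.
\end{proof}

We call $C$ a \emph{product cone} if, in suitable coordinates $x=(x',y)\in\R^m\times\R^k$ with $k\ge0$,
\[
C=-2\log r+\log q(\theta),\qquad r=|x'|,\quad\theta=x'/r,\quad 0<q\in C^\infty(S^{m-1}).
\]
If $z\ne0$ is a singular point of a cone $C$, then $C_{z,r}\to C$ as $r\to\infty$, so $\Theta(C,z)\le\Theta(C)$. The identity $x\cdot\nabla C=-2$ shows that the tangent cones at $z$ are invariant in the direction $z$. They also keep the invariances of $C$. Hence \emph{finitely many passages to a tangent cone lead from any cone to a product cone of no larger density}.

Let $C$ be a product cone. Then $m\ge3$ since $e^C\in L^1_\loc$, and the mean of $q$ is $2(m-2)$ by \eqref{mass}. Let $-\Lambda_1<-\Lambda_2\le\cdots$ be the eigenvalues of $-\Delta_{S^{m-1}}-q$, with orthonormal eigenfunctions $\phi_1>0,\phi_2,\dots$. We have
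\begin{equation}\label{Lam}
2(m-2)\le\Lambda_1\le(m-2)^2/4.
\end{equation}
The first inequality comes from testing with a constant, and it is strict unless $q$ is constant. The second comes from stability and the optimality of Hardy's inequality. In particular $m\ge10$, and $C=C_0$ if $N=10$.

Let $\gamma_C\in(2,(m-2)/2]$ be the smaller root of $\beta(m-2-\beta)=\Lambda_1$, and put $\psi:=r^{-\gamma_C}\phi_1$. Let $\xi\in H^1$ vanish for $r\ge\rho$ and be either compactly supported or periodic in $y$. Then, with integrals over one period in the second case,
\begin{equation}\label{coer}
Q_{e^C}(\xi)\ge\int\psi^2|\nabla(\xi/\psi)|^2,\qquad Q_{e^C}(\xi)\ge j_0^2\rho^{-2}\int\xi^2,
\end{equation}
where $j_0$ is the first zero of the Bessel function $J_0$. Indeed, off the axis $\{r=0\}$, the function $\psi$ solves $(\Delta+e^C)\psi=0$, and $r^{-(m-2)/2}J_0(j_0r/\rho)\phi_1$ is a positive supersolution of $-\Delta-e^C-j_0^2\rho^{-2}$ for $r<\rho$. The axis has zero capacity, so \eqref{coer} follows from the ground state substitution.

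\subsection{Persistence of the radial singularity}
The purpose of this subsection is to prove the following.

\begin{prop}\label{open}
The set $\cR$ is nonempty and open. If $N\ge11$, so is $\cS$.
\end{prop}

For $N\ge11$, the smooth radial solution $Y$ of $-\Delta Y=e^Y$ with $Y(0)=0$ satisfies $Y<C_0$ and $Y=C_0-b|x|^{-\gamma}(1+o(1))$ at infinity, with $b>0$ (see \cite{JL,DGLV}). It is stable by Hardy's inequality. We first prove a rigidity lemma.

\begin{lem}\label{rigid}
Let $N\ge11$. There is $\tau_0>0$ such that every stable solution $U$ in $\R^N$ with $|U-C_0|\le\tau_0$ for $|x|\ge1$ is a translate of $C_0$ or of some $Y_{0,\rho}$.
\end{lem}
\begin{proof}
In the variable $t=\log|x|$, the function $w=U-C_0$ satisfies
\[
Lw:=w_{tt}+nw_t+\Delta_{S^{N-1}}w+2nw=-2n(e^w-1-w).
\]
The separated solutions of $Lw=0$ are $e^{-\beta t}H_\ell$, where $H_\ell$ is a spherical harmonic of degree $\ell$ and $\beta(n-\beta)=2n-\ell(\ell+n)$. The only such exponents in $[0,\gamma]$ are $\beta=1$, with $\ell=1$, and $\beta=\gamma$, with $\ell=0$.

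We use the standard linear theory on cylinders \cite{LM}. Since $[0,1/2]$ contains no exponent, $L$ is invertible, with compatible inverses, on the spaces of functions that are $O(1)$ and $O(e^{-t/2})$. As $|Lw|\le K\tau_0|w|$, a cut-off and a Neumann series give $w=O(e^{-t/2})$ if $\tau_0$ is small. Next, if $w=O(e^{-at})$ and $a'\in(a,2a]$ is not an exponent, then $w$ is a sum of separated solutions with $\beta\in[a,a')$, up to $O(e^{-a't})$. Hence $w=e^{-t}H_1+O(e^{-3t/2})$. A translation of $U$ removes the first term, and further iterations give $w=c|x|^{-\gamma}+o(|x|^{-\gamma})$.

Now $Y_{0,\rho}=C_0-b\rho^{-\gamma}|x|^{-\gamma}(1+o(1))$. By Lemma~\ref{comp} in large balls, $Y_{0,\rho}\le U$ if $-b\rho^{-\gamma}<c$, and $U\le Y_{0,\rho}$ if $-b\rho^{-\gamma}>c$. If $c<0$, it follows that $U=Y_{0,\rho}$ for some $\rho$. If $c\ge0$, we let $\rho\to\infty$ and obtain $U\ge C_0$. Then $U=C_0$ by Lemma~\ref{strong}.
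\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Given $V>0$, the function $v=(-\Delta)^{-1}V$ solves \eqref{E} with $\lambda=1$ and $p=\log V-v$. By Proposition~\ref{known}~(iii), taking $V$ equal to the first Dirichlet eigenvalue of $\Omega$ gives $p\in\cR$. Taking $V=2n|x-x_0|^{-2}$ gives a continuous $p$, which lies in $\cS$ when $N\ge11$ by Hardy's inequality.

Let $p_j\to p\in\cR\cup\cS$. By Proposition~\ref{known} and Lemma~\ref{cpt}, $v_j^*\to v^*$ in $H^1_\loc$, and locally uniformly on the regular set of $v^*$. By Lemma~\ref{comp}~(ii), $v^*_j$ is uniformly bounded near $\pl\Omega$. Hence $\cR$ is open.

Let $N\ge11$ and $p\in\cS$, with singular point $x_0$, and put $w_j=\log V_j^*$. Fix $\tau\le\tau_0$ with $2ne^\tau<n^2/4$, and then $\rho$ with $|\log V^*-C_0(\cdot-x_0)|\le\tau/2$ in $B_{2\rho}(x_0)$. Let $x_j$ be a singular point of $w_j$ if there is one, and otherwise a maximum point of $w_j$. Then $x_j\to x_0$, and
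\[
r_j:=\inf\{r>0;\ |w_j-C_0(\cdot-x_j)|\le\tau\text{ for }r\le|x-x_j|\le\rho\}\to0.
\]
Suppose that $r_j>0$ along a subsequence. By Lemmata~\ref{cpt} and \ref{rigid}, we may assume that $(w_j)_{x_j,r_j}$ converges to a translate of $C_0$ or of a dilation of $Y$. By the choice of $x_j$, the limit is centered at the origin. It is not $C_0$, by the minimality of $r_j$. Hence $w_j$ is bounded, and $w_j\le C_0(\cdot-x_j)$ in $B_{r_j}(x_j)$ for large $j$. Whether $r_j>0$ or not, we obtain for large $j$
\[
V_j^*\le2ne^\tau|x-x_j|^{-2}+K\quad\text{in }\Omega.
\]
By Hardy's inequality, $\mu_1(V_j^*)$ is attained, and the normalized eigenfunctions are bounded in $H^1_0(\Omega)$. Their weak limits are nontrivial eigenfunctions of $-\Delta-V^*$. Therefore $\liminf\mu_1(V^*_j)\ge\mu_1(V^*)>0$.

By Proposition~\ref{known}~(iii), $v_j^*$ is then unbounded for large $j$, so $r_j=0$. Thus $x_j$ is the only singular point. By Lemma~\ref{rigid}, every limit of $(w_j)_{x_j,r}$ as $r\to0$ equals $C_0$. Hence $p_j\in\cS$.
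\end{proof}

\section{Instability of the other cones}\label{sec-inst}
In this section $C$ is a product cone. Let $\T^k=(\R/2\pi\mathbb Z)^k$ and
\[
T:=\{r<1\}\subset\R^m\times\T^k,\qquad \Sigma:=\{1/2\le r\le1\}.
\]
Proposition~\ref{known} also holds on $T$. Let $g\in C^\infty(\pl T)$, and take for $p$ the harmonic extension of $g$. We write $\kappa(g):=\log\lambda^*(p)$. The problem
\begin{equation}\label{tube}
-\Delta U=e^U\quad\text{in }T,\qquad U=g\quad\text{on }\pl T
\end{equation}
has a unique stable solution if $\kappa(g)\ge0$. This solution is smooth and strictly stable if $\kappa(g)>0$, and extremal if $\kappa(g)=0$. The function $\kappa$ is concave and $1$-Lipschitz, and $\kappa(g+c)=\kappa(g)-c$ for constants $c$. Since $C$ is stable and unbounded, $\kappa(C)=0$.

\begin{prop}\label{inst}
Let $C\ne C_0$ be a product cone. Set $b=\phi_1(\theta)\cos y_1$ if $k\ge1$, and $b=\phi_2(\theta)$ if $k=0$. Let $U_s$ be the extremal solution of \eqref{tube} with
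\[
g=g_s:=C+sb+\kappa(C+sb).
\]
If $s>0$ is small, then $\Theta(U_s,x)<\Theta(C)$ at every singular point $x$ of $U_s$.
\end{prop}

Note that $\|g_s-C\|_{C^4(\pl T)}\le Ks$. We need the following estimate.

\begin{lem}\label{close}
For each $\rho\in(0,1)$ there are $s_0,K>0$ such that, if $\|g-C\|_{C^4(\pl T)}\le s\le s_0$, the stable solution $U$ of \eqref{tube} satisfies
\[
\|U-C\|_{C^3(\{\rho\le r\le1\})}\le Ks,\qquad\int_T\psi^2\Big|\nabla\frac{U-C}{\psi}\Big|^2\le Ks^2.
\]
\end{lem}
\begin{proof}
Write $U-C=\xi+G$, where $\xi\in H^1_0(T)$, $G$ is supported in $\Sigma$ and $\|G\|_{C^2}\le Ks$. We have $-\Delta(U-C)=c\,(U-C)$ with
\[
0\le c=\frac{e^U-e^C}{U-C}\le\frac{e^U+e^C}{2}.
\]
Since $U$ is stable, $Q_c\ge\frac12Q_{e^C}$. Moreover $\|c\|_{L^2}\le K$ by Proposition~\ref{known}~(ii). Hence
\[
\tfrac12Q_{e^C}(\xi)\le Q_c(\xi)=\int_T(\Delta G+cG)\xi\le Ks\|\xi\|_{L^2}.
\]
By \eqref{coer}, this gives the second estimate and $\|U-C\|_{L^2}\le Ks$. Lemma~\ref{cpt} shows that $U\to C$ locally uniformly in $\{0<r<1\}$ as $s\to0$, and Lemma~\ref{comp}~(ii) bounds $U$ near $\pl T$. So $c$ is bounded in $\{r\ge\rho/2\}$, and elliptic estimates give the first inequality.
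\end{proof}

By higher order reflection in $r$, we fix a linear operator $X$ that extends functions on $T$ to $\R^m\times\T^k$. It preserves $C^2$ regularity across $\pl T$, and
\[
X\xi=0\ \text{ for }r\ge2,\qquad\|X\xi\|_{C^2(\{1\le r\le2\})}\le K\|\xi\|_{C^2(\Sigma)}.
\]
We identify functions on $\R^m\times\T^k$ with periodic functions on $\R^N$.

\begin{proof}[Proof of Proposition \ref{inst}]
Suppose that, along a sequence $s\to0$, there are singular points $x_s=(x_s',y_s)$ with $\Theta(U_s,x_s)\ge\Theta(C)$. By Lemma~\ref{close} and periodicity, we may assume that $x_s\to x_0=(0,y_0)$.

\emph{Step 1: a bound at all scales.} The function $\widetilde U=C+X(U_s-C)$ solves $-\Delta\widetilde U=e^{\widetilde U}+F$ in $\R^N$, where $F$ is supported in $\{1\le r\le2\}$ and $|F|\le Ks$. The difference $\widetilde U-C$ is periodic and supported in $\{r\le2\}$, and $k<N-2$. Hence $\cE(\widetilde U_{x_s,R})\to\Theta(C)$ as $R\to\infty$. Put $Z_s=(x-x_s)\cdot\nabla\widetilde U+2$. Integrating \eqref{mono} over $(0,R)$ and using $\Theta(U_s,x_s)\ge\Theta(C)$, we get
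\[
\int_{B_R(x_s)}\frac{Z_s^2}{|x-x_s|^N}\le o(1)+\frac1n\int_{B_R(x_s)}\frac{|F||Z_s|}{|x-x_s|^{N-2}}\quad\text{as }R\to\infty.
\]
Since $m>4$, we have $\int F^2|x-x_s|^{4-N}\le Ks^2$. Young's inequality gives
\begin{equation}\label{Z}
\int_{\R^N}Z_s^2\,|x-x_s|^{-N}dx\le Ks^2.
\end{equation}

\emph{Step 2: linearization.} In $T$ we have
\[
Z_s=(x-x_s)\cdot\nabla(U_s-C)-x_s'\cdot\nabla_{x'}C.
\]
The map $z\mapsto\|z\cdot\nabla_{x'}C\|_{L^2(\Sigma)}$ is a norm on $\R^m$, because $C$ is singular exactly on the axis. So \eqref{Z} and Lemma~\ref{close} give $|x_s'|\le Ks$. Along a subsequence, $x_s'/s\to z$ and $(U_s-C)/s\to w$ in $C^2_\loc(\{0<r\le1\})$. The limit satisfies
\begin{equation}\label{lin}
(\Delta+e^C)w=0,\qquad w=b+c\ \text{ on }\pl T,\qquad\int_T\psi^2|\nabla(w/\psi)|^2<\infty,
\end{equation}
where $c$ is a constant. By Fatou's lemma, $(x-x_0)\cdot\nabla w-z\cdot\nabla_{x'}C$ belongs to $L^2(|x-x_0|^{-N}dx)$ near $x_0$.

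The Jacobi field $z\cdot\nabla_{x'}C$ is homogeneous of degree $-1$. Its angular part therefore lies in the eigenspace of $-\Delta_{S^{m-1}}-q$ with eigenvalue $-(m-3)$. Put $h_i(r,y)=\int_{S^{m-1}}w\phi_i$ and $\mathcal D=r\pl_r+(y-y_0)\cdot\nabla_y$. We conclude that
\begin{equation}\label{L2}
\mathcal Dh_i\in L^2(|x-x_0|^{-N}dx)\ \text{ near }x_0\qquad\text{whenever }\Lambda_i>m-3.
\end{equation}
By \eqref{Lam}, this applies to $i=1$.

\emph{Step 3: the case $k=0$.} Here $q$ is not constant, so \eqref{L2} also applies to $i=2$ by Lemma~\ref{hersch}. For $i=1,2$ we have
\[
h_i''+\frac{N-1}{r}h_i'+\frac{\Lambda_i}{r^2}h_i=0,\qquad0<\Lambda_i\le\frac{n^2}{4}.
\]
Every nonzero solution has $|rh_i'|\to\infty$ as $r\to0$. Thus \eqref{L2} forces $h_1=h_2=0$. At $r=1$ this means $c\int\phi_1=0$ and $1+c\int\phi_2=0$, which is impossible.

\emph{Step 4: the case $k\ge1$.} Put $H=r^{\gamma_C}h_1$ and $M=m-2\gamma_C\ge2$. By \eqref{lin},
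\[
H_{rr}+\frac{M-1}{r}H_r+\Delta_yH=0,\qquad\int r^{M-1}|\nabla H|^2\,dr\,dy<\infty,
\]
and $H=c'+\cos y_1$ at $r=1$, for a constant $c'$. Expand $H$ in a Fourier series in $y$. The energy bound excludes the singular solution of each radial equation, and the regular solution does not vanish at $r=1$. Hence $H=c'+I(r)\cos y_1$, where $I$ is even and analytic with $I(0)>0$.

The cosine has no degenerate critical point. So the first nonzero homogeneous term $P$ in the Taylor expansion of $H$ at $(0,y_0)$ has degree $j\le2<\gamma_C$. The leading term of $\mathcal Dh_1=r^{-\gamma_C}(\mathcal D-\gamma_C)H$ is then $(j-\gamma_C)r^{-\gamma_C}P$. It is nonzero and homogeneous of negative degree, which contradicts \eqref{L2}.
\end{proof}

\section{Generic structure of the extremal solution}\label{sec-dense}
Fix $p_0\in C(\overline\Omega)$ and $\ep>0$, and set
\[
\cB_\ep:=\{p\in C(\overline\Omega);\ \|p-p_0\|_{L^\infty}\le\ep,\ p=p_0\text{ on }\pl\Omega\}.
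\]
Throughout this section we assume that
\begin{equation}\label{H}
\cB_{2\ep}\cap\cR=\emptyset,
\end{equation}
and our aim is the following.

\begin{prop}\label{dense}
If \eqref{H} holds, then $N\ge11$ and $\cB_\ep\cap\cS\ne\emptyset$.
\end{prop}

\subsection{Attained solutions}
Let $D\subset\R^N$ be open. We say that $U$ is \emph{attained in $D$} if there are $p_j\in\cB_\ep$, $\lambda_j<\lambda^*(p_j)$, $x_j\in\Omega$ and $r_j\to0$ with $\operatorname{dist}(x_j,\pl\Omega)/r_j\to\infty$ such that
\begin{equation}\label{att}
w_j:=(\log V_j)_{x_j,r_j}\to U\ \text{ in }L^1_\loc(D),\qquad(p_j-p_0)(x_j+r_j\,\cdot)\to0\ \text{ in }C_\loc(D).
\end{equation}
Here $V_j$ is the potential $V_{\lambda_j}$ for the datum $p_j$. Since $p_0$ is uniformly continuous, Lemma~\ref{cpt} shows that $U$ is a stable solution of $-\Delta U=e^U$. It also shows that $w_j\to U$ locally uniformly on the regular set.

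By a diagonal argument, translations, dilations and $L^1_\loc$ limits of attained functions are attained. Let $\cU$ be the set of functions attained in $\R^N$. It contains all tangent cones of attained functions.

\begin{lem}\label{least}
Among the cones in $\cU$ there is one of least density, and it can be chosen to be a product cone.
\end{lem}
\begin{proof}
Take $p_j=p_0$ and $\lambda_j\uparrow\lambda^*$. Let $x_j$ be a maximum point of $V_j$, and let $r_j=V_j(x_j)^{-1/2}$. Since $p_0\notin\cR$, we have $r_j\to0$ and $v_{\lambda_j}(x_j)\to\infty$.

The function $h_j=v_{\lambda_j}(x_j)-v_{\lambda_j}(x_j+r_j\,\cdot)$ satisfies $h_j\ge-K$, $|\Delta h_j|\le1$ and $h_j(0)=0$, and it equals $v_{\lambda_j}(x_j)$ on the rescaled boundary. If that boundary stayed at bounded distance, its harmonic measure at $0$, relative to a fixed large ball, would be bounded below. This would give $h_j(0)\to\infty$. So $\operatorname{dist}(x_j,\pl\Omega)/r_j\to\infty$.

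As $w_j\le w_j(0)=0$, a subsequence of $w_j$ converges to an element of $\cU$. Its limits under dilation are cones in $\cU$. The cones in $\cU$ form a compact set, so $\Theta$ attains its minimum there. Passing to tangent cones gives a product cone in $\cU$ of no larger density.
\end{proof}

From now on, $C$ denotes the product cone of Lemma~\ref{least}.

\begin{lem}\label{leaf}
For every $\tau>0$ there is a smooth $W\in\cU$, independent of $y$, such that $W<C$ and $\|W-C\|_{C^4(\{1/2\le r\le2\})}\le\tau$.
\end{lem}
\begin{proof}
Take a sequence as in \eqref{att} for $C$, a point $x_*$ with $r=1$, and a small $\tau'>0$. Keeping $p_j$ fixed, decrease $\lambda_j$ until $w_j(x_*)$ has dropped by $\tau'$. By Lemma~\ref{cpt} we obtain $W\in\cU$ with $W\le C$ and $C(x_*)-W(x_*)=\tau'$. By Lemma~\ref{strong}, $W$ is smooth. The difference $\Psi=C-W$ is positive and solves
\[
-\Delta\Psi=e^C(1-e^{-\Psi}),\qquad 0\le-\Delta\Psi\le Kr^{-2}\Psi.
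\]
Harnack's inequality and the interior gradient estimate give $|\nabla\log\Psi|\le K/r$.

Let $e\in\R^k$ and $\Psi_e=\Psi(x',y+e)$. For $\rho>0$ put $a=\exp(K|e|/\rho)\ge1$. Then $\Psi\le a\Psi_e$ on $\{r=\rho\}$. By concavity, $-\Delta(a\Psi_e)\ge e^C(1-e^{-a\Psi_e})$. Hence $\xi=(\Psi-a\Psi_e)_+$ vanishes on $\{r=\rho\}$ and satisfies $-\Delta\xi\le e^C\xi$. Testing with $\zeta(y)^2\xi$ and using \eqref{coer}, we get
\[
j_0^2\rho^{-2}\int_{r<\rho}\zeta^2\xi^2\le\int_{r<\rho}|\nabla\zeta|^2\xi^2.
\]
Since $\{W_{0,R}\}_{R\ge1}$ is precompact, $\int_{B_R}\Psi^2\le KR^N$. We may therefore take $\zeta=e^{-|y|/\rho}$, and $j_0>1$ gives $\xi=0$ in $\{r<\rho\}$.

Letting $\rho\to\infty$, we find $\Psi\le\Psi_e$ for every $e$. So $W$ does not depend on $y$. Finally, Harnack's inequality and Schauder estimates give $\|\Psi\|_{C^4(\{1/2\le r\le2\})}\le K\tau'$.
\end{proof}

\subsection{Surgery}
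For $\lambda$ fixed, a positive function $V\in C(\overline\Omega)$ is the potential of a solution of \eqref{E} with the \emph{datum} $\log(V/\lambda)-(-\Delta)^{-1}V$.

\begin{lem}\label{path}
Let $V^\sigma$ be a continuous path of positive functions in $C(\overline\Omega)$ whose data lie in $\cB_{2\ep}$. If $\mu_1(V^\sigma)>0$ at one point of the path, then this holds along the whole path.
\end{lem}
\begin{proof}
Otherwise $\mu_1(V^\sigma)=0$ for some $\sigma$. By Proposition~\ref{known}~(iii), the corresponding datum belongs to $\cR$, contrary to \eqref{H}.
\end{proof}

For a function $U$ with $-\Delta U>0$, we define its \emph{defect} by $\delta(U):=\log(-\Delta U)-U$.

\begin{lem}\label{surgery}
Let $W\in\cU$, and let $A$ be a compact set of regular points of $W$. Let $\omega_\sigma$, $0\le\sigma\le1$, be a continuous path in $C^2(\R^N)$ of functions supported in $A$. Assume that $\omega_0=0$ and that $|\delta(W+\omega_\sigma)|\le\ep/2$ on $A$. Then $-\Delta(W+\omega_1)$ is stable in $\R^N$, and $W+\omega_1$ is attained in every open set where its defect vanishes.
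\end{lem}
\begin{proof}
Take a sequence as in \eqref{att} for $W$, and add $\omega_\sigma((\cdot-x_j)/r_j)$ to $v_{\lambda_j}$. In the rescaled variable, the potential becomes $e^{w_j}-\Delta\omega_\sigma$, and the datum changes by
\begin{equation}\label{change}
\log(e^{w_j}-\Delta\omega_\sigma)-w_j-\omega_\sigma.
\end{equation}
This is zero outside $A$, and it converges to $\delta(W+\omega_\sigma)$ uniformly on $A\times[0,1]$. By the second condition in \eqref{att}, the new data lie in $\cB_\ep$ for large $j$. By Lemma~\ref{path}, the new potentials have $\mu_1>0$. So they belong to the stable branches of the new data, with $\lambda_j<\lambda^*$. Both claims follow on letting $j\to\infty$.
\end{proof}

We apply this lemma to the following paths. Let $g\in C^\infty(\pl T)$ satisfy $\kappa(g)=0$ and $\|g-C\|_{C^4}\le\tau$, and let $W$ be given by Lemma~\ref{leaf}. Since $W<C$ on $\pl T$, we have $\kappa(W)>0$. By concavity, $g^t=(1-t)W+tg$ satisfies $\kappa(g^t)>0$ for $0\le t<1$.

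Let $U^t$, $0\le t\le1$, be the stable solution of \eqref{tube} with boundary value $g^t$. Then $U^0=W$, and $U^t$ is smooth in $(x,t)$ for $t<1$. By Proposition~\ref{known} and Lemma~\ref{close}, as $t\uparrow1$ we have $U^t\to U^1$ in $H^1(T)\cap C^2(\Sigma)$ and $e^{U^t}\to e^{U^1}$ in $L^1(T)$. Set
\[
\omega^t:=X(U^t-W).
\]
The defect of $W+\omega^t$ vanishes for $r\le1$ and for $r\ge2$. By Lemma~\ref{close}, $\|\omega^t\|_{C^2(\{1\le r\le2\})}\le K\tau$. We fix $\tau$ so small that
\begin{equation}\label{defect}
|\delta(W+\omega^t)|\le\ep/4\qquad\text{for all }t\in[0,1].
\end{equation}

\begin{lem}\label{radial}
We have $C=C_0$.
\end{lem}
\begin{proof}
Suppose not, and take $g=g_s$ from Proposition~\ref{inst} with $s$ small. Then $U^1=U_s$. Fix $t_0<1$ and $\zeta\in C_c^\infty(\R^k;[0,1])$ with $\zeta=1$ on the unit ball ($\zeta=1$ if $k=0$). Put
\[
\omega_\sigma(x):=\omega^{\sigma t_0\zeta(y/R)}(x),\qquad0\le\sigma\le1.
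\]
These functions have support in a fixed compact set, because $\omega^0=0$. Their Laplacians differ from $\Delta\omega^t$, evaluated at $t=\sigma t_0\zeta(y/R)$, by $O(1/R)$. By \eqref{defect}, Lemma~\ref{surgery} applies for all large $R$. Letting $R\to\infty$ and then $t_0\uparrow1$, we obtain two facts: $U_s$ is attained in $\{r<1\}$, and $\widetilde V:=-\Delta(W+\omega^1)$ is stable in $\R^N$.

If $U_s$ has a singular point, its tangent cones there belong to $\cU$. By Proposition~\ref{inst} their density is less than $\Theta(C)$, contrary to Lemma~\ref{least}.

If $U_s$ is bounded, then the first Dirichlet eigenvalue of $-\Delta-\widetilde V$ in $T$ is zero, since $U_s$ is extremal and $\widetilde V=e^{U_s}$ in $T$. The first eigenvalue in $\{r<2\}\subset\R^m\times\T^k$ is then negative. Cutting off the periodic eigenfunction slowly in $y$ contradicts the stability of $\widetilde V$.
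\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Proposition \ref{dense}]
By Lemma~\ref{radial}, $C_0\in\cU$. Suppose first that $N=10$. Take $\zeta\in C^\infty_c(\R;[0,1])$ with $\zeta=1$ on $[0,1]$, and set
\[
\omega_\sigma=\sigma s\,\zeta(L^{-1}\log|x|)\,\theta_1,\qquad\theta=x/|x|.
\]
The defect of $C_0+\omega_\sigma$ is $O(s)$, uniformly for $L\ge1$. Fix $s>0$ small. By Lemma~\ref{surgery}, the potential $(16+9s\theta_1)|x|^{-2}$ is stable in $\{1<|x|<e^L\}$ for every $L$. As in \eqref{Lam}, the first eigenvalue of $-\Delta_{S^9}-16-9s\theta_1$ is then at least $-n^2/4=-16$. But it is less than $-16$, because the constants have Rayleigh quotient $-16$ and are not eigenfunctions. Hence $N\ge11$.

Now use the path $\omega^t$ with $g=C_0$. Here $T=B_1$ and $U^1=C_0$, and $\omega^t\ge0$ in $B_1$ by Lemma~\ref{comp}. Add $\omega^t((\cdot-x_j)/r_j)$ to $v_{\lambda_j}$ as in Lemma~\ref{surgery}. In $B_1$, the change \eqref{change} of the datum equals
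\[
\log\big(e^{W-w_j}+(1-e^{W-w_j})e^{-\omega^t}\big).
\]
This is continuous even for $t=1$, and it tends to zero as $j\to\infty$, uniformly in $t\in[0,1]$. Together with \eqref{defect}, this shows that for one large $j$ the new data $p^t$ lie in $\cB_\ep$ for all $t\in[0,1]$. Let $V^t$ be the new potentials. They are bounded below by a positive constant, and $V^t\to V^1$ in $L^1(\Omega)$ as $t\uparrow1$.

Take $0\le\chi\in C_c^\infty(\Omega)$, nonzero and so small that the data of $V^t+\sigma\chi$ lie in $\cB_{2\ep}$ for $t<1$ and $0\le\sigma\le1$. Lemma~\ref{path} gives $\mu_1(V^t+\chi)>0$ for $t<1$. Hence $Q_{V^1}(\xi)\ge\int\chi\xi^2$ on $H^1_0(\Omega)$.

The function $V^1-2n|x-x_j|^{-2}$ is bounded and $2n<n^2/4$. So $\mu_1(V^1)$ is attained by a positive function, and therefore $\mu_1(V^1)>0$. The solution $(-\Delta)^{-1}V^1\in H^1_0(\Omega)$ is stable and unbounded, so it is the extremal solution for $p^1$ by Proposition~\ref{known}~(iii). Thus $p^1\in\cS$.
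\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Openness and nonemptiness are contained in Proposition~\ref{open}. By Proposition~\ref{dense}, each set $\cB_{2\ep}$ meets $\cR$ if $N=10$, and meets $\cR\cup\cS$ if $N\ge11$.
\end{proof}

\section{Grow-up rate}\label{sec-rate}
In this section $N\ge11$, so that $n>2\gamma$. We write $\Phi:=v^*-u$ and $V:=\lambda^*e^{p+u}$. Constants are independent of $t$.

\subsection{Upper bound}
The next estimate bounds the height of $u$ by the size of $\Phi$ at a fixed scale.

\begin{prop}\label{inner}
Assume that $0\le u<v^*$ and $\pl_tu\ge0$. Let $\Omega'\Subset\Omega$ and $0<4r_0<\operatorname{dist}(\Omega',\pl\Omega)$. Then, for $x\in\Omega'$ and $t>0$,
\[
u(x,t)\le\frac2\gamma\Big(-\inf_{B_{r_0}(x)}\log\Phi(\cdot,t)\Big)_++K.
\]
\end{prop}
\begin{proof}
Fix $x$ and $t$. We have $-\Delta u\le V\le V^*$ and $-\Delta\Phi\ge V^*-V\ge V\Phi$. Hence
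\begin{equation}\label{log}
-\Delta\log\Phi\ge V+|\nabla\log\Phi|^2\ge-\Delta u+|\nabla\log\Phi|^2.
\end{equation}
Let $A(s)$ and $B(s)$ be the means of $\log\Phi$ and $u$ on $\pl B_{e^{-s}}(x)$. Put $s_0=-\log r_0$ and $S=u(x,t)/2-K_1$, where $K_1$ is a large constant. We may assume that $S>s_0$.

Let $r=e^{-S}$. If $K_1$ is large, Lemma~\ref{eps}~(ii) gives $\int_{B_r(x)}V\ge\ep_0r^n$. Since $V=e^{-\Phi}V^*$ and $\int_{B_r(x)}V^*\le Kr^n$, we get $\inf_{B_r(x)}\Phi\le K$. As $\Phi$ is positive and superharmonic, its mean on $\pl B_r(x)$ is at most $K$. Also $\int_{B_r(x)}V^*\ge\ep_0r^n$, so Lemma~\ref{cpt} shows that the mean of $v^*$ on $\pl B_r(x)$ is at least $2S-K$. With Jensen's inequality, we obtain
\begin{equation}\label{ends}
A(S)\le K,\qquad B(S)\ge2S-K,\qquad B(s_0)\le K.
\end{equation}

For a cut-off function $\zeta$, \eqref{log} gives $\int\zeta^2(-\Delta\log\Phi)\le4\int|\nabla\zeta|^2$. Hence $0\le A'\le K$ on $[s_0,\infty)$. Integrating \eqref{log} over $B_{e^{-s}}(x)$ and using the Cauchy--Schwarz inequality on spheres, we find
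\[
A'(s)\ge B'(s)+\int_s^\infty e^{-n(\sigma-s)}A'(\sigma)^2\,d\sigma.
\]
Insert $A'^2\ge2\gamma A'-\gamma^2$ and integrate over $[s_0,S]$. Since $A'$ is bounded, \eqref{ends} shows that $a:=A(S)-A(s_0)$ satisfies
\[
a\ge2S+\frac{2\gamma a-\gamma^2S}{n}-K.
\]
Now $2n-\gamma^2=\gamma(n-2\gamma)$, so $a\ge\gamma S-K$. Therefore $\gamma S\le K-A(s_0)$, which is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{rate}}
\begin{proof}[Proof of \textup{(i)}]
Take $\lambda\in(\lambda_0,\lambda^*)$. By comparison it suffices to bound the solution with $u_0=v_\lambda$. This solution satisfies $\pl_tu\ge0$ and $V\ge V_\lambda$. So $\pl_t\Phi-\Delta\Phi=V^*-V\ge V_\lambda\Phi$. Let $\varphi_\lambda>0$ be the first eigenfunction of $-\Delta-V_\lambda$. By Hopf's lemma and comparison, $\Phi\ge ce^{-\mu_1(V_\lambda)t}\varphi_\lambda$ with $c>0$. Proposition~\ref{inner} gives
\[
\|u(t)\|_{L^\infty(\Omega')}\le\frac{2\mu_1(V_\lambda)}{\gamma}\,t+K.
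\]
Finally, $\mu_1(V_\lambda)\downarrow\mu_1(V^*)$ as $\lambda\uparrow\lambda^*$, by monotone convergence.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
The upper bound follows from (i), since $u\le v^*$ and $v^*$ is bounded away from $x_0$. Let $\mu=\mu_1(V^*)$, with eigenfunction $\varphi>0$. Near $x_0$ we have $-\Delta\varphi\ge cV^*=-c\Delta v^*$ for some $c>0$. The maximum principle there, and Hopf's lemma elsewhere, give $v^*\le K\varphi$. Since $\pl_t\Phi-\Delta\Phi\le V^*\Phi$ and $Q_{V^*}\ge0$, comparison in $H^1_0(\Omega)$ yields $\Phi\le Ke^{-\mu t}\varphi$.

Let $\beta\in(\gamma,n/2)$, so that $\beta(n-\beta)>2n$. In a small ball around $x_0$, the operator $-\Delta-V^*-\mu$ is coercive, and $|x-x_0|^{-\beta}$ is an $H^1$ supersolution. Hence $\varphi\le K|x-x_0|^{-\beta}$. At points with $|x-x_0|=e^{-\mu t/\beta}$ we get $\Phi\le K$, and so
\[
u(x,t)\ge v^*(x)-K\ge\frac{2\mu}{\beta}\,t-K
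\]
for large $t$. Letting $\beta\downarrow\gamma$ completes the proof.
\end{proof}

\appendix
\section{Some basic lemmata}
The first lemma is the usual minimality of stable solutions.

\begin{lem}\label{comp}
Let $u\in H^1(D)$ be a stable solution in a bounded open set $D$, with $p$ bounded.
\begin{enumerate}
\item[(i)] If $\overline u\in H^1(D)$, $-\Delta\overline u\ge e^{p+\overline u}$ and $u\le\overline u$ on $\pl D$, then $u\le\overline u$.
\item[(ii)] Let $D$ be the layer of width $\tau$ along the boundary of a fixed smooth domain. If $u\le M$ on $\pl D$, and $\tau$ is small in terms of $M$ and $\sup p$, then $u\le M+1$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\xi=(u-\overline u)_+\ne0$, then $\int|\nabla\xi|^2\le\int e^p(e^u-e^{\overline u})\xi<\int e^{p+u}\xi^2$, contrary to stability. For (ii), take $\overline u=M+e^{M+1+\sup p}(-\Delta_D)^{-1}1$, which is at most $M+1$ for small $\tau$.
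\end{proof}

For $p=0$ and solutions, the next lemma is contained in \cite{Fa,Wa}. We need it for weights and subsolutions, so we give the proof.

\begin{lem}\label{eps}
Let $u\in H^1(B_r)$ and $V=e^{p+u}\in L^1(B_r)$. Assume that $V$ is stable and $-\Delta u\le V$. Put $M=r^{-n}\int_{B_r}V$. There are $\ep_0,K>0$, depending only on $N$ and a bound for the oscillation of $p$, such that
\begin{enumerate}
\item[(i)] $\int_{B_{r/2}}V\le Kr^n$ and $\int_{B_{r/2}}V^2\le KMr^{N-4}$;
\item[(ii)] if $M\le\ep_0$, then $r^2V\le KM$ in $B_{r/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $r=1$ and $|p|\le K$. Let $\zeta$ be a cut-off function. The first estimate follows from $Q_V(\zeta)\ge0$. Let $u_l=\min\{u,l\}$. Test the differential inequality with $\zeta^2e^{u_l}$, and the stability with $\zeta e^{u_l/2}$. The terms that are linear in $\nabla\zeta$ contain the gradient of a function of $u$ lying between $0$ and $e^u$. Integrating them by parts, we get
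\[
\int\zeta^2e^{u_l}|\nabla u_l|^2\le\int Ve^{u_l}\zeta^2+KM,\qquad\int Ve^{u_l}\zeta^2\le\frac14\int\zeta^2e^{u_l}|\nabla u_l|^2+KM.
\]
Letting $l\to\infty$ proves (i).

Let $z\ge0$ be the Newton potential of $V$ in $B_1$. Since $e^{u-z}$ is subharmonic, $e^{u-z}\le KM$ in $B_{1/2}$. Also $|\{z>1\}\cap B_1|\le KM^a$ with $a=N/(N-1)$. Splitting $B_\rho$ according to whether $z\le1$, and using (i), we obtain for $\rho\le1/2$
\[
\rho^{-n}\int_{B_\rho}V\le K\rho^2M+K\rho^{-n}M^{(1+a)/2}.
\]
The right-hand side is at most $M/2$ if first $\rho$ and then $M$ are small. Iterating around each $x\in B_{1/2}$ gives $\int_{B_\rho(x)}V\le KM\rho^{n+\alpha}$ for $\rho\le1/2$ and some $\alpha>0$. Hence $z\le K$ in $B_{1/2}$, and (ii) follows.
\end{proof}

The last lemma is a special case of a theorem of El Soufi and Ilias \cite{EI}.

\begin{lem}\label{hersch}
Let $N\ge4$, and let $q\in C^\infty(S^{N-1})$ be nonconstant with mean $2(N-2)$. Then the second eigenvalue $-\Lambda_2$ of $-\Delta_{S^{N-1}}-q$ satisfies $\Lambda_2>N-3$.
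\end{lem}
\begin{proof}
Put $d=N-1$. By Hersch's lemma \cite{He}, there is a conformal diffeomorphism $\Gamma$ of $S^d$ whose components $\Gamma_i$ are orthogonal to the first eigenfunction. We have $\sum\Gamma_i^2=1$ and $\sum|\nabla\Gamma_i|^2=dJ^{2/d}$, where the Jacobian $J$ has mean one. Summing the variational inequalities for the $\Gamma_i$ and using Jensen's inequality, we get
\[
-\Lambda_2\le d-2(N-2)=-(N-3).
\]
If equality holds, then $J\equiv1$, so $\Gamma$ is an isometry, and each $\Gamma_i$ is an eigenfunction. This forces $q$ to be constant.
\end{proof}

\end{document}
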